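\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tw]{Definition}
\newtheorem{uw}[tw]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}

\title{Joinings and the isomorphism problem for smooth flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider two smooth area-preserving flows on surfaces, with non-degenerate fixed points, whose foliations satisfy a Diophantine condition of full measure. We show that they are disjoint unless they have the same genus, the same number of saddles, the same logarithmic constants at the saddles, and groups of periods with the same rational span. Two rigidity theorems follow. In every genus, a smooth time change of such a minimal flow is either disjoint from it or cohomologous to it. Two such Arnol'd flows with one saddle are either disjoint or topologically conjugate. The last statement fails for two saddles, whatever condition of full measure is imposed.
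\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
An area-preserving flow on a surface comes with geometric data: the genus, the periods of the closed $1$-form which defines it, and the eigenvalues at its saddles. We ask which of these can be recovered from the flow regarded only as a measure-preserving system.

For a linear flow on the torus the answer is classical, because the periods are the eigenvalues of the Koopman representation. Flows with saddles are typically weakly mixing~\cite{U1,Rav}, so they have no such eigenvalues. The model for an answer is then Ratner's work on horocycle flows and their time changes~\cite{R1,R2,R3}, where measurable isomorphisms and joinings are shown to have a geometric origin.

We prove that the periods of a typical surface flow remain, up to rational equivalence, an invariant of isomorphism, and even of non-disjointness. We also obtain analogues of Ratner's rigidity in two situations, and show that it fails in a third.

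\subsection{Ratner's property and earlier work}
Ratner's arguments rest on the slow drift of nearby orbits along the flow. Fr\k{a}czek and Lema\'nczyk~\cite{FL} brought this mechanism to special flows, and Fayad and Kanigowski~\cite{FK} adapted it to roof functions with singularities. Our starting point is the paper of Kanigowski and Ku\l{}aga-Przymus~\cite{KK}. They proved a switchable Ratner property, and deduced mild mixing, for symmetric logarithmic singularities over interval exchanges of bounded type. Typical asymmetric singularities were treated in~\cite{KKU}, and Zhai~\cite{Zh} proved that typical Arnol'd flows have minimal self-joinings.

Less is known about joinings of two different flows. A flow has been compared with its own rescalings by Kanigowski, Lema\'nczyk and Ulcigrai~\cite{KLU} in genus one, and by Berk and Ulcigrai~\cite{BU} in higher genus. Dong and Kanigowski~\cite{DK} showed that smooth time changes of typical von Neumann flows on the torus are cohomologous or disjoint. The closest result to ours is due to Fr\k{a}czek, Kanigowski and Ulcigrai~\cite{FKU}: almost every \emph{pair} of minimal flows with simple saddles is spectrally disjoint. Spectral disjointness is stronger than the disjointness we prove. However, a statement about almost every pair does not identify the exceptional pairs, and does not apply to two flows with the same foliation. Our results concern \emph{every} pair in a set of full measure, and include flows with saddle loops.

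\subsection{Main results and their consequences}\label{se:main}
Let $M$ be a closed oriented surface with a smooth area form $\Omega$, and let $\eta$ be a closed Morse $1$-form. The vector field $W$ given by $\iota_W\Omega=\eta$ preserves $\Omega$. We assume, as is typically the case, that every saddle connection is a loop which separates $M$.

By a \emph{flow} $\cT=(\varphi_t)$ we mean the restriction to a minimal component $M_0$ containing at least one saddle. Either $M_0=M$, or $M_0$ is bounded by saddle loops. We multiply $\Omega$ and $\eta$ by a common constant so that $M_0$ has area one. The \emph{period group} of $\cT$ is
$$
\Gamma(\cT)=\Big\{\int_\gamma\eta:\ \gamma\in H_1(M_0,\Z)\Big\}\subset\R .
$$
The flow is a special flow over an interval exchange transformation (IET), under a roof function with logarithmic singularities. Their coefficients will be called the \emph{logarithmic constants} of $\cT$ (Section~\ref{se:roof}).

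In Section~\ref{se:reg} we define \emph{regular} flows. Regularity is a Diophantine condition on the foliation alone. It holds for Lebesgue almost every value of the relative periods of $\eta$, and then for every area form.

\begin{tw}\label{main}
Let $\cT$ and $\cT'$ be regular flows which are not disjoint. Then:
\begin{enumerate}[(i)]
\item their minimal components have the same genus and the same number of saddles;
\item $\Gamma(\cT)$ and $\Gamma(\cT')$ span the same $\Q$-subspace of $\R$;
\item $\cT$ and $\cT'$ have the same logarithmic constants, counted with multiplicity.
\end{enumerate}
\end{tw}

\begin{wn}
Among regular flows that are minimal on a closed surface, the genus, the rational span of the periods and the eigenvalues at the saddles are invariants of measure-theoretic isomorphism.
\end{wn}

Two flows are \emph{cohomologous} if they are special flows over the same IET $T$, under roof functions which differ by $U\circ T-U$ with $U$ continuous. They are then conjugate by a homeomorphism between the complements of their saddles and loops.

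\begin{tw}\label{timechange}
Let $\cT$ be a regular flow of any genus with at most one boundary loop, and let $\cT'$ be a smooth time change of $\cT$. Then $\cT$ and $\cT'$ are either disjoint or cohomologous.
\end{tw}

An \emph{Arnol'd flow} is a flow of genus one. Each of its saddles carries a boundary loop. In the classical case of one saddle we can solve the isomorphism problem.

\begin{tw}\label{arnold}
Any two regular Arnol'd flows with one saddle are either disjoint or cohomologous. In particular, they are isomorphic if and only if they are cohomologous.
\end{tw}

In Section~\ref{se:ex} we define a smooth family $\cT_{\alpha,\beta}$ of Arnol'd flows with two saddles. Here $\alpha$ is the rotation number and $\beta$ is the relative period between the saddles.

\begin{tw}\label{exotic}
Let $E\subset\T^2$ be any set of full measure. For almost every $\alpha$ and almost every $\beta$ there are uncountably many $\beta'$, with $(\alpha,\beta')\in E$, such that the flows $\cT_{\alpha,\beta'}$ are all isomorphic to $\cT_{\alpha,\beta}$ and no two of them are topologically orbit equivalent.
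\end{tw}

\begin{uw}
Theorem~\ref{exotic} shows that the absolute periods in Theorem~\ref{main}(ii) cannot be replaced by the relative ones. Two questions remain open here. We do not know whether relative periods are invariants for typical flows on closed surfaces of higher genus, nor whether (ii) can always be improved to $\Gamma(\cT)=\Gamma(\cT')$.
\end{uw}

\section{Basic definitions}
\subsection{Special flows}
For a transformation $T$ and a function $f$ put $f^{(n)}=f+f\circ T+\dots+f\circ T^{n-1}$. The special flow over $T$ under $f>0$ acts on $\{(x,s):0\le s<f(x)\}$ by increasing $s$ at unit speed, with $(x,f(x))$ identified with $(Tx,0)$. We call $x$ the \emph{base point} and $s$ the \emph{height} of $(x,s)$.

\subsection{Joinings}
A \emph{joining} of two flows is an invariant measure for the product flow with the given marginals. The flows are \emph{disjoint} if the product measure is the only joining. Two ergodic flows which are not disjoint have an ergodic joining different from the product.

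\subsection{Translation surfaces}
Collapse each boundary loop of $M_0$ to a point. The oriented measured foliation of $\cT$ becomes equivalent to the vertical foliation of a translation surface $S$ of area one, with $dx=\eta$. We say that $S$ is a \emph{model} for $\cT$. The saddles correspond to a finite set $\Sigma\subset S$. Interior saddles give simple zeros, and saddles with loops give marked regular points.

For $\gamma\in H_1(S,\Sigma;\R)$ write $\eta(\gamma)=\int_\gamma dx$ and $v(\gamma)=\int_\gamma dy$. The \emph{asymptotic cycle} $c\in H_1(S,\R)$ of the vertical flow is Poincar\'e dual to $\eta$, so the intersection number $\langle\gamma,c\rangle$ equals $\pm\eta(\gamma)$.

Let $S_j$ be obtained from $S$ by multiplying $dx$ by $e^j$ and $dy$ by $e^{-j}$. Let $\|\cdot\|_j$ be the Hodge norm of $S_j$ on $H_1(S,\R)$ and on $H^1(S,\R)$. It changes by a factor at most $e^{|i-j|}$ between scales $i$ and $j$. The asymptotic cycle of $S_j$ is $e^jc$.

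\section{Regular flows}\label{se:reg}
``Almost every'' refers to the Masur--Veech measure on a component of a stratum with marked points. The Teichm\"uller flow $S\mapsto S_j$ is mixing for this measure~\cite{Ma,Ve}.

Fix a small $\kappa\in(0,1/2)$ and a large $N$. Let $Q(S)$ be the least $Q\ge1$ with the following three properties.
\begin{enumerate}[(Q1)]
\item A vertical segment of length $t$ crosses a horizontal segment $J$ of length at most $3$ a number of times which differs from $t|J|$ by at most $Q(1+t)^{1-\kappa}$.
\item If a closed curve $\gamma$ consists of a vertical segment of length $t$ and a path of length $\ell$, then $\|\gamma-tc\|_0\le Q\,(\ell+(1+t)^{1-\kappa})$.
\item $\min(|\eta(\gamma)|,|v(\gamma)|)\ge Q^{-1}\|\gamma\|_0^{-N}$ for every non-zero $\gamma\in H_1(S,\Z)$.
\end{enumerate}
The function $Q$ is finite almost everywhere. Indeed, (Q1) and (Q2) are the power-saving bounds for deviations of ergodic integrals~\cite{Zo,Fo,AF}, which are classical in genus one. Property (Q3) follows from the Borel--Cantelli lemma in period coordinates.

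The definition shows that $Q(S_s)\le KQ(S)$ for $|s|\le1$, with $K$ uniform. By the ergodic theorem, almost every orbit is within time $o(|j|)$ of a fixed set on which $Q$ is bounded. Hence $Q(S_j)=e^{o(|j|)}$, and
$$
Q^*(S)=\sup_{k\ge0}Q(S_{-k})\,e^{-\kappa k/2}
$$
is finite almost everywhere.

Call a compact subset $\cK$ of the stratum \emph{admissible} if $Q^*$ is bounded on it and, for every surface in it, the horizontal and vertical flows are uniquely ergodic and both $\eta$ and $v$ are injective on $H_1(S,\Sigma;\Z)$. Such surfaces have no horizontal or vertical saddle connection. There are admissible sets of measure arbitrarily close to one.

\begin{df}
The surface $S$ is \emph{regular} if the following hold.
\begin{enumerate}[(R1)]
\item For each $\vep>0$ there is an admissible set $\cK$ such that the set of $j\in\N$ with $S_j\in\cK$ has a density, and this density exceeds $1-\vep$.
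\item $S$ is Oseledets regular for $\|\cdot\|_j$ on $H^1(S,\R)$, with no zero exponent, and only the multiples of $\eta$ have exponent $-1$.
\item $c$ is not an eigenvector of a non-scalar rational matrix.
\end{enumerate}
A flow is regular if it has a regular model.
\end{df}

Almost every $S$ is regular; for (R2) see Forni~\cite{Fo}. By Fubini's theorem, almost every choice of relative periods of $\eta$ gives a regular flow. Regularity is preserved by the Teichm\"uller flow and by reflection. We write $E^+$ and $E^-$ for the sums of the Oseledets spaces with positive and with negative exponents.

Once $\cK$ is chosen, we call $j$ \emph{good} if $S_j\in\cK$. Every $j$ is within $o(j)$ of a good integer. This gives three facts which we use freely.
\begin{itemize}
\item $Q(S_j)=e^{o(j)}$.
\item $H_1(S,\Z)$ has a basis, depending on $j$, in which the maximum norm of the coordinates agrees with $\|\cdot\|_j$ up to a factor $e^{o(j)}$.
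\item Any two points of $S_j$ are joined by a chain of $e^{o(j)}$ segments of length at most one, and two transverse segments of length at most one cross at most $e^{o(j)}$ times.
\end{itemize}

\section{Special flow representation}\label{se:roof}
Choose a horizontal segment $I\subset S\setminus\Sigma$ whose endpoints lie on outgoing vertical separatrices, and are reached from $\Sigma$ without crossing $I$. The first return map $T$ is an IET with one discontinuity for each incoming separatrix. Let $\dist(x)$ be the distance from $x\in I$ to the set of discontinuities.

The flow $\cT$ is the special flow over $T$ under a function $f$ with $\int_If=1$, smooth away from the discontinuities (see~\cite{FU,Rav}). Near a discontinuity $a$,
\begin{equation}\label{roof}
f'(a+s)=-\frac{C_a^\pm}{s}+O(|\log|s||),\qquad f''(a+s)=\frac{C_a^\pm}{s^2}+O\Big(\frac1{|s|}\Big),
\end{equation}
where $\pm$ is the sign of $s$. These $C_a^\pm>0$ are the logarithmic constants. If the saddle has eigenvalues $\pm\chi$, then $C_a^\pm=1/\chi$, except on the side of a loop, where the constant is $2/\chi$. With $A=\sum_a(C_a^+-C_a^-)$, there is a number $B$ such that
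\begin{equation}\label{AB}
\int_{\dist(x)>s}f'(x)\,dx=A\log s+B+o(1)\qquad(s\to0).
\end{equation}

Let $F$ have bounded variation and vanish outside a subinterval of $I$ of length at most $3e^{-j}$. Property (Q1) for $S_j$ gives Koksma's inequality: summing over the crossings of $I$ by a vertical segment of length $\tau$ in $S$,
\begin{equation}\label{koksma}
\Big|\sum F-\tau\int F\Big|\le Q(S_j)\,(1+\tau e^{-j})^{1-\kappa}\operatorname{Var}F .
\end{equation}

The function $\dist^{-p}$ is integrable for $p<1$. So, by the ergodic theorem, almost every $x$ satisfies
\begin{equation}\label{tame}
\sum_{0\le k<n}\frac1{\dist(T^kx)}\le K_\vep\, n^{1+\vep}\qquad\text{for all }\vep>0,\ n\ge1.
\end{equation}
Let $\gamma(x,n)$ be the vertical segment from $x$ to $T^nx$, closed up along $I$. For $x$ as in~\eqref{tame}, apply~\eqref{koksma} with $j=0$ to $f$ truncated at distance $n^{-2}$ from the discontinuities. This gives
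\begin{equation}\label{time}
f^{(n)}(x)=v(\gamma(x,n))+O(n^{1-\kappa/2}).
\end{equation}

\begin{df}
A \emph{passage} of $x$ at scale $j$ is a crossing of a horizontal separatrix of $S_j$ by the forward vertical orbit of $x$. We describe it by a triple $(t,d,C)$. Here $t\ge0$ is the time of the crossing and $d$ is the signed distance from $\Sigma$ along the separatrix, both measured in $S_j$. The number $C$ is the logarithmic constant of the corresponding side of the adjacent incoming vertical separatrix.
\end{df}

For bounded $d$ and large $j$, passages correspond bijectively to the visits $T^nx=a+de^{-j}$, and the two times differ by $O(e^{-j})$ in $S_j$.

\section{Shear and drift}\label{se:drift}
From now until the end of Section~\ref{se:rigid}, $\cT=(\varphi_t)$ and $\cT'=(\varphi'_t)$ are regular flows, and $\rho$ is an ergodic joining different from the product. Primes mark objects attached to $\cT'$, except that its roof function is called $g$. The group
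$$
\Pi=\{r\in\R:\ (\Id\times\varphi'_r)_*\rho=\rho\}
$$
is closed. It is not $\R$, since $\cT'$ is ergodic and $\rho$ is not the product. So $\Pi$ is discrete. Fix $\theta\in(0,1/2)$ so small that $4\theta C<|r|$ for every logarithmic constant $C$ of either flow and every non-zero $r\in\Pi$.

By Egorov's theorem there is a set $\cG\subset M_0\times M_0'$ with $\rho(\cG)>1/2$ on which:
\begin{itemize}
\item both heights are at most a constant $H$;
\item the base points lie in compact subintervals of the interiors of $I$ and $I'$, and satisfy~\eqref{tame} uniformly;
\item the empirical measures of the forward orbits converge to $\rho$ uniformly.
\end{itemize}

\subsection{The drift of a joining}
Let $z=(p,q)$ and $\tilde z=(\tilde p,\tilde q)$ be in $\cG$, with $p=(x,s)$ and $\tilde p=(x+u,\tilde s)$. As long as the iterates of $[x,x+u]$ contain no discontinuity, define the \emph{shear}
$$
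\sigma(t)=f^{(n)}(x+u)-f^{(n)}(x)+s-\tilde s,\qquad\text{where } f^{(n)}(x)\le s+t<f^{(n+1)}(x).
$$
Then $\varphi_{t+\sigma(t)}\tilde p$ is reached from $T^nx+u$ in the same time as $\varphi_tp$ is reached from $T^nx$. Define $\sigma'$ in the same way from $q$ and $\tilde q$, whose base points are $y$ and $y+u'$. The \emph{drift} is $\delta=\sigma-\sigma'$.

The next lemma is a form of Ratner's argument~\cite{R2}. Its use for two different flows comes from~\cite{KLU}.

\begin{lm}\label{drift}
Consider a sequence of such pairs with $u,u'\to0$, and times $t_k\to\infty$. Suppose that on $[0,t_k]$ the shears are defined and have total variation $o(t_k)$, and that the drifts are uniformly bounded. Then every limit of the distributions of $\delta(t)$, for $t$ uniform in $[0,t_k]$, is carried by $\Pi$.
\end{lm}
\begin{proof}
Let $z_t$ denote the orbit of $z$, and let $\nu$ be a limit of the distributions of $(z_t,\delta(t))$. The variation of $\delta$ is $o(t_k)$, so $\nu$ is invariant under the flow acting on the first coordinate. Its first marginal is the ergodic measure $\rho$. Hence $\nu=\rho\otimes P$, where $P$ is the limit distribution of the drift.

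Outside a small proportion of times the heights of $z_t$ are bounded, and then $\tilde z_{t+\sigma(t)}$ is close to $(\Id\times\varphi'_{\delta(t)})z_t$. The map $t\mapsto t+\sigma(t)$ changes Lebesgue measure on $[0,t_k]$ by $o(t_k)$ in total variation. So the distribution of $\tilde z_{t+\sigma(t)}$ tends to $\rho$, and
$$
\rho=\int(\Id\times\varphi_r')_*\rho\,dP(r).
$$
By ergodicity, $P$-almost every $r$ lies in $\Pi$.
\end{proof}

\subsection{The shear at a good scale}
\begin{df}
The pair $(x,x+\hat ue^{-j})$ is \emph{clean at scale $j$} if $|\hat u|\le\theta\min(1,|d|)$ for every passage of $x$ with $0\le t\le2$.
\end{df}

The following estimate is related to those of Ulcigrai~\cite{U2} used in~\cite{KK}. It covers symmetric and asymmetric singularities at once.

\begin{lm}\label{shear}
Fix an admissible set. Let $j$ be good and let the pair of base points $(x,x+\hat ue^{-j})$ be clean at scale $j$. For $D\ge1$ and $0\le t\le1$,
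$$
\sigma(te^j)-\sigma(0)=\hat u\,\big(B-A(j-\log D)\big)\,t-\sum C\log\Big(1+\frac{\hat u}d\Big)+O(D^{-\kappa/2})+o(1).
$$
The sum is over the visits with $|d|\le D$ completed by time $te^j$. The term $o(1)$ tends to $0$ as $j\to\infty$ with $D$ fixed. The variation of $\sigma$ on $[0,e^j]$ is $e^{o(j)}$.
\end{lm}
\begin{proof}
Put $u=\hat ue^{-j}$. Cleanness gives $|u|\le\theta\dist(T^kx)$ for all iterates involved. So the shear is defined, and~\eqref{tame} bounds its variation.

Boundedly many visits have $|d|\le D$, by (Q1). By~\eqref{roof}, each contributes $-C\log(1+\hat u/d)+o(1)$.

Group the other visits into the shells $e^{-i-1}<\dist\le e^{-i}$ with $0\le i\le j-\log D$, adding the rest of $I$ to the shell $i=0$. Since $j$ is good, $Q(S_i)=O(e^{\kappa(j-i)/2})$. On the $i$-th shell $f'$ has variation $O(e^i)$. By~\eqref{koksma}, replacing the sum of $uf'$ over this shell by $u\tau\int f'$ costs
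$$
O\big(e^{-j}e^ie^{\kappa(j-i)/2}e^{(1-\kappa)(j-i)}\big)=O(e^{-\kappa(j-i)/2}).
$$
The shell is visited $O(e^{j-i})$ times, so the second-order Taylor terms add up to $O(e^{-(j-i)})$. Summing over $i$ gives the error $O(D^{-\kappa/2})$.

Finally $\tau=te^j+O(e^{(1-\kappa/2)j})$ by~\eqref{time}, and~\eqref{AB} gives the linear term.
\end{proof}

Along good scales we can pass to a subsequence for which the pointed surfaces $(S_j,x)$ converge to some $(S_\infty,x_\infty)$ with $S_\infty\in\cK$. If $x$ belongs to a clean pair with $\hat u$ bounded away from $0$, the limit orbit avoids $\Sigma$ for $0<t<2$. Its passages with $0<t<1$ will be called the \emph{limit passages}.

There are no horizontal saddle connections in $S_\infty$. So passages with $|d|\le D$ stay separated in time along the sequence, and distinct limit passages have distinct times. By unique ergodicity of the horizontal flow, each horizontal separatrix carries $D(1+o(1))$ limit passages with $|d|\le D$, as $D\to\infty$.

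\begin{pr}\label{jumps}
Let $j\to\infty$ along integers good for $S'$. Let $z_j,\tilde z_j\in\cG$ be such that $(y,y+\hat u_j'e^{-j})$ is clean at scale $j$, with $\hat u'_j\to\hat u'\ne0$.
\begin{enumerate}[(a)]
\item For fixed $\vep>0$, it is impossible that $|u|\le e^{-(1+\vep)j}$ for all $j$ in the sequence.
\item Suppose that the $j$ are also good for $S$, that $(x,x+\hat u_je^{-j})$ is clean with $\hat u_j\to\hat u\neq0$, and that both sequences of pointed surfaces converge. Then the limit passages of $x$ and of $y$ occur at the same times, and simultaneous passages satisfy
\begin{equation}\label{equal}
C\log(1+\hat u/d)=C'\log(1+\hat u'/d').
\end{equation}
\item If in (b) also $A=A'$ and $\hat u_j=\hat u_j'$ for all $j$, then $B=B'$.
\end{enumerate}
\end{pr}
\begin{proof}
In case (a), \eqref{tame} shows that $\sigma$ is defined on $[0,e^j]$ and has variation $o(1)$. So in all cases Lemma~\ref{shear} gives
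$$
\delta(te^j)=\delta(0)+\lambda_{j,D}\,t+J_{j,D}(t)+O(D^{-\kappa/2})+o(1).
$$
Here $J_{j,D}$ is a step function with boundedly many bounded jumps. Moreover $\lambda_{j,D}=O(j)$, and $\lambda_{j,D}-\lambda_{j,1}$ is bounded in $j$.

Suppose that $|\lambda_{j,1}|\to\infty$ along a subsequence, and consider $0\le t\le1/|\lambda_{j,1}|$. For fixed $D$ and large $j$, this interval contains at most one jump from each flow. Lemma~\ref{drift} applies, since the interval has length at least a constant times $e^j/j$ in the original time. After rescaling the interval to $[0,1]$, the drift is within $O(D^{-\kappa/2})$ of a function with slope $\pm1$ and at most two jumps. As $D$ is arbitrary, its limit distribution has no atoms. This is impossible because $\Pi$ is countable.

So the slopes are bounded. Along a subsequence, $\delta(te^j)$ converges almost everywhere on $(0,1)$ to a function $\delta_\infty$ with one-sided limits. The jump of $\delta_\infty$ at $t$ is the sum of $-C\log(1+\hat u/d)$, if $x$ has a limit passage at $t$, and of $C'\log(1+\hat u'/d')$, if $y$ has one. The first term is absent in case (a).

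By Lemma~\ref{drift}, $\delta_\infty$ takes values in $\Pi$ almost everywhere, so its jumps lie in $\Pi$. By the choice of $\theta$, all the jumps vanish. Each of the two terms is non-zero when present. This proves (a) and (b).

In case (c), $\lambda_{j,D}\to\hat u(B-B')$ for every $D$, and the jumps cancel. So $\delta_\infty$ is affine with slope $\hat u(B-B')$. It takes values in $\Pi$, so the slope is zero.
\end{proof}

\subsection{Finding clean pairs}
A triple $x,x_1,x_2$ is \emph{clean at scale $j$} if both $(x,x_1)$ and $(x,x_2)$ are.

\begin{lm}\label{clean}
Fix $\vep>0$, an admissible set and a compact interval $I_0$ in the interior of $I$. There are $\ell$ and $K$ with the following property for all large $j_1<j_2$.

Suppose that at most $\vep(j_2-j_1)$ integers in $[j_1,j_2]$ are not good. Let $X\subset I_0$ have diameter at most $e^{-j_1}$, and suppose that it cannot be covered by $Ke^{3\vep(j_2-j_1)}$ intervals of length $e^{-j_2}$. Then for some good $j\in[j_1,j_2]$ the set $X$ contains a triple which is clean at scale $j$, with mutual distances at least $e^{-j-\ell}$.

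If moreover an affine map of fixed non-zero slope sends $X$ into a compact interval in the interior of $I'$, and good means good for both surfaces, the image of the triple can be required to be clean too.
\end{lm}
\begin{proof}
Let $j$ be good, and let $Z\subset I$ be the set of points whose vertical orbit hits $\Sigma$ within time $2$ in $S_j$. By (Q1), an interval of length $3e^{-j}$ contains boundedly many points of $Z$.

Consider a passage of $x\in I_0$ with $t\le2$ and $|d|\le1$, with $|d|$ minimal on its side. It spans, together with the orbit of $x$, a rectangle with no singular point inside. The far side of this rectangle meets $I$ in a point of $Z$. So every passage with $t\le2$ satisfies $|d|\ge r(x):=\min(1,e^j\dist(x,Z))$.

An interval of length $e^{-j}$, with the $e^{-j-\ell}$-neighbourhood of $Z$ removed, can be cut into $O(\ell)$ intervals, each of length at most $\theta e^{-j}\min r$. Any three points in one of these intervals form a clean triple. Hence a subset of diameter at most $e^{-j}$ with no triple as required is covered by $K_1\ell$ intervals of length $e^{-j-\ell}$, where $K_1$ does not depend on $\ell$. For two flows, add to $Z$ the preimage of the corresponding set in $I'$, and change $K_1$.

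Choose an integer $\ell$ with $K_1\ell\le e^{\vep\ell}$. Some residue class modulo $\ell$ contains at most $\vep(j_2-j_1)/\ell$ integers of $[j_1,j_2]$ that are not good. Refine a cover of $X$ along this class. If there were no triple, each good step would multiply the number of intervals by at most $e^{\vep\ell}$, and each other step by at most $e^{2\ell}$. This contradicts the assumption on $X$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
\subsection{The idea of the proof}
We do not establish Ratner's property for all close pairs of points. We use the drift only at good scales, where it forbids the second coordinate of $\rho$ from spreading out once the first is known. The projection of $\rho$ to $I\times I'$ is therefore one-dimensional.

It follows that the two flows return together to within $e^{-j}$ of their starting points after a time about $e^j$. Independent flows would need a time about $e^{2j}$. The Diophantine conditions turn these coincidences into a single linear map between the homology groups. Proposition~\ref{jumps} then matches the saddles.

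\subsection{Proof}
\subsubsection{Core of the proof}
A \emph{$(j,b)$-return} is a pair $z,z_t\in\cG$ with $H<t\le e^{(1+b)j}$, whose base points are within $e^{-j}$ of each other in both coordinates. It determines closed curves $\gamma=\gamma(x,n)$ and $\gamma'=\gamma(y,n')$ with $n,n'\ge1$, and
\begin{equation}\label{sync}
|f^{(n)}(x)-t|\le H,\qquad |g^{(n')}(y)-t|\le H .
\end{equation}
We will prove three lemmas.

\begin{lm}\label{square}
For every large $j$ there is a square in $I\times I'$ of side $e^{-j}$ such that the points of $\cG$ lying over it have measure at least $e^{-j-o(j)}$.
\end{lm}

\begin{lm}\label{linear}
There are $b_0>0$, $\mu\ne0$ and an isomorphism $L\colon H_1(S,\Q)\to H_1(S',\Q)$ such that $Lc=c'$ and $\eta'\circ L=\mu\eta$. For each $b\in(0,b_0]$ and all large $j$, the classes $(\gamma,\gamma')$ of the $(j,b)$-returns span the graph of $L$.
\end{lm}

\begin{lm}\label{match}
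There are a sequence of scales $j\to\infty$, good for both surfaces, and pairs $z_j,\tilde z_j\in\cG$ as in Proposition~\ref{jumps}(b), with $\hat u_j'=\mu\hat u_j$, such that the limit passages of $y$ are exactly the triples $(t,\mu d,C)$, where $(t,d,C)$ runs over the limit passages of $x$.
\end{lm}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{linear} shows that the genus $\mathbf g$ is the same for both flows. The coordinates of $c$ in an integral basis generate $\Gamma(\cT)$. Since $Lc=c'$, we obtain (ii).

Two limit passages of $x$ determine a class in $H_1(S_\infty,\Sigma;\Z)$: follow the first separatrix to the orbit of $x_\infty$, then the orbit, then the second separatrix back to $\Sigma$. Its vertical period is the difference of the two times. These classes generate $H_1(S_\infty,\Sigma;\Z)$. Indeed, the horizontal flow is minimal, so the orbit segment and long initial arcs of the horizontal separatrices cut $S_\infty$ into discs.

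Since $v$ is injective, the differences of passage times generate a group of rank $2\mathbf g+|\Sigma|-1$. By Lemma~\ref{match} this group is the same for both flows. So $|\Sigma|=|\Sigma'|$, which completes (i).

Both surfaces therefore have the same number $2(2\mathbf g-2+|\Sigma|)$ of horizontal separatrices. Counting the limit passages with $|d|\le D$, as $D\to\infty$, gives
\begin{equation}\label{mu}
|\mu|=1 .
\end{equation}
Counting only those with a given constant $C$ gives (iii).
\end{proof}

\subsubsection{Proof of Lemma~\ref{square}}
Fix $\vep>0$. Choose an admissible set for $S'$ whose good integers have density greater than $1-\vep$, and let $\ell$ be given by Lemma~\ref{clean} for $\cT'$.

By Proposition~\ref{jumps}(a), there is $j_1$ such that for no good $i\ge j_1$ are there two points of $\cG$ with $|u|\le e^{-(1+\vep)i}$ whose base points in $I'$ form a clean pair at scale $i$ with $|u'|\ge e^{-i-\ell}$.

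Let $j$ be large, and let $J\subset I$ have length $e^{-(1+\vep)j}$. Consider the base points in $I'$ of those points of $\cG$ whose first base point lies in $J$. Split them into $O(e^{j_1})$ sets of diameter $e^{-j_1}$. By Lemma~\ref{clean}, they are covered by $O(e^{3\vep j})$ intervals of length $e^{-j}$.

So $\cG$ lies over $O(e^{(1+4\vep)j})$ squares of side $e^{-j}$. As $\rho(\cG)>1/2$ and $\vep$ is arbitrary, the lemma follows.\qed

\subsubsection{Proof of Lemma~\ref{linear}}
Below, $K$ denotes constants depending only on $N$ and the two genera. By (Q2), \eqref{time} and~\eqref{sync}, every $(j,b)$-return satisfies
\begin{equation}\label{size}
\|\gamma\|_j,\ \|\gamma'\|'_j\le e^{bj+o(j)},\qquad |v(\gamma)-v'(\gamma')|=O\big(e^{(1+b)(1-\kappa/2)j}\big).
\end{equation}
By Lemma~\ref{square} and Poincar\'e recurrence for the time-$2H$ map, there is for each large $j$ a return with $t\le e^{j+o(j)}$. Its class $\gamma$ is non-zero, as $v(\gamma)>0$. Then (Q3) for $S_j$ gives $t=e^{j+o(j)}$. We call it the \emph{short return} at scale $j$.

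Let $W(j,b)\subset H_1(S,\Q)\oplus H_1(S',\Q)$ be the span of the classes of all $(j,b)$-returns.

\paragraph{Step 1: for small $b$ and large $j$, both projections are injective on $W(j,b)$.}
Suppose that $W(j,b)$ contains a non-zero element with first component $0$. Choose a basis of $W(j,b)$ made of returns. By Cramer's rule, some non-zero integer combination of the basis, with coefficients at most $e^{Kbj+o(j)}$, has the form $(0,\zeta)$. By~\eqref{size},
$$
|v'(\zeta)|\le e^{(1-\kappa/2+Kb)j+o(j)},\qquad \|\zeta\|_j'\le e^{Kbj+o(j)}.
$$
On the other hand, (Q3) for $S_j'$ gives $|v'(\zeta)|\ge e^{(1-Kb)j-o(j)}$. This is a contradiction if $b\le b_0$ and $b_0$ is small enough. The other projection is treated in the same way.

\paragraph{Step 2: for every $b>0$ and large $j$, both projections are onto.}
Let $V(b)$ be the projection of $W(j,b)$ to $H_1(S,\Q)$. Fix a large $R$, and put $b_k=bR^{k-2\mathbf g}$ for $0\le k\le 2\mathbf g$; in this step $b_0$ denotes the first of these numbers. The spaces $V(b_k)$ are non-zero and increasing, so $V(b_k)=V(b_{k+1})$ for some $k$.

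Suppose that this space is proper. By Cramer's rule it is annihilated, for the intersection form, by a non-zero integer class $\zeta$ with $\|\zeta\|_j\le e^{Kb_kj+o(j)}$.

Let $\gamma$ come from the short return at scale $\lfloor(1+b_{k+1}/2)j\rfloor$. It lies in $V(b_{k+1})$, and its vertical length in $S_j$ is $\tau=e^{b_{k+1}j/2+o(j)}$. Since $\langle\zeta,\gamma\rangle=0$, (Q2) for $S_j$ gives
$$
\tau\,e^j|\eta(\zeta)|\le e^{o(j)}\,\tau^{1-\kappa}\,\|\zeta\|_j .
$$
By (Q3), $e^j|\eta(\zeta)|\ge e^{-o(j)}\|\zeta\|_j^{-N}$. So $\tau^\kappa\le e^{o(j)}\|\zeta\|_j^{N+1}$, and hence $\kappa b_{k+1}\le Kb_k$. This is false for large $R$. The same argument applies to $S'$.

\paragraph{Step 3: conclusion.}
Let $b_0$ be the constant of Step~1. For $b\le b_0$ and large $j$, the space $W(j,b)$ is the graph of an isomorphism. We have $W(j,b)\subset W(j,b_0)$ and $W(j+1,b_0/2)\subset W(j,b_0)$. By dimension these inclusions are equalities. So the isomorphism, which we call $L$, does not depend on $b$ or on large $j$.

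Along the short returns, $\gamma/t\to c$ and $\gamma'/t\to c'$, by (Q2) and~\eqref{time}. Therefore $Lc=c'$.

The class $w=\eta'\circ L$ satisfies $|w(\gamma)|\le e^{-j}$ on all $(j,b)$-returns, and these span $H_1(S,\Q)$. By Cramer's rule, $\|w\|_j\le e^{(-1+Kb)j+o(j)}$ for every small $b$. So $w$ has exponent $-1$, and (R2) gives $w=\mu\eta$.\qed

\subsubsection{Proof of Lemma~\ref{match}}
Choose admissible sets such that the integers good for both surfaces have proportion greater than $9/10$ in $[j,(1+b_0)j]$ for all large $j$.

Consider the points of $\cG$ over the square of Lemma~\ref{square}. By averaging, some orbit visits this set at $e^{b_0j-o(j)}$ or more of the times $2Hk\le e^{(1+b_0)j}$. Any two of these visits form a $(j,b_0)$-return. By Lemma~\ref{linear}, their base points satisfy $u'=\mu u$. So the base points in $I'$ are the images of those in $I$ under an affine map of slope $\mu$.

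By (Q2) and (Q3) at scale $(1+b_0)j$, the base points in $I$ are $e^{-(1+b_0)j-o(j)}$-separated. Hence at least $e^{b_0j-o(j)}$ intervals of length $e^{-(1+b_0)j}$ are needed to cover them.

Lemma~\ref{clean}, with $\vep=1/10$, now gives a good scale $i\in[j,(1+b_0)j]$ and a triple of visits which is clean at scale $i$ for both flows. Let $j\to\infty$ and pass to a subsequence. The two rescaled displacements in $I$ converge to distinct non-zero numbers $\hat u_1,\hat u_2$. Those in $I'$ converge to $\mu\hat u_1,\mu\hat u_2$.

Apply Proposition~\ref{jumps}(b) to both pairs. The limit passages occur at the same times, and for simultaneous passages the function
$$
s\mapsto C\log(1+s/d)-C'\log(1+\mu s/d')
$$
vanishes at $0$, $\hat u_1$ and $\hat u_2$. Its derivative $C/(d+s)-C'/(d'/\mu+s)$ then has two zeros, so it vanishes identically. Thus $C'=C$ and $d'=\mu d$.\qed

\section{Proofs of Theorems~\ref{timechange} and~\ref{arnold}}\label{se:rigid}
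\subsection{Reduction to a cohomology class}
Let $\Delta$ be a function on $I$ which is continuous on each exchanged interval and has one-sided limits at the endpoints. Its \emph{boundary} $\partial\Delta\in\R^\Sigma$ assigns to $P\in\Sigma$ the alternating sum of the one-sided limits at the endpoints attached to $P$. We use three properties from~\cite[Section~3.1]{MMY2}.
\begin{itemize}
\item $\sum_P\partial_P\Delta=\int_I\Delta'$ if $\Delta$ is piecewise absolutely continuous.
\item $\partial$ is unchanged when $T$ is replaced by a Rauzy--Veech induced map and $\Delta$ by its sums up to the return time.
\item A piecewise constant function has zero boundary exactly when it is given by a class in $H^1(S,\R)$, evaluated on the return loops.
\end{itemize}
The next lemma repeats the argument of Marmi, Moussa and Yoccoz~\cite{MMY1}, under the slightly weaker smoothness which we need.

\begin{lm}\label{reduce}
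Suppose that $\Delta$ is $C^2$ inside each exchanged interval, that $\Delta'=O(1+|\log\dist|)$ and $\Delta''=O(1/\dist)$, and that $\partial\Delta=0$. Then there is $w\in E^+$ such that $\Delta^{(n)}(x)-w(\gamma(x,n))$ is bounded.
\end{lm}
\begin{proof}
One step of Rauzy--Veech induction shortens the interval at most by half. So for large $k$ it produces an interval $I_k$ with $e^{-k}\le|I_k|\le2e^{-k}$. By (Q1)--(Q3), the return times to $I_k$ are $e^{k+o(k)}$. The return loops generate $H_1(S,\Z)$ and have norm $\|\cdot\|_k$ at most $e^{o(k)}$. Each return to $I_{k+1}$ consists of $e^{o(k)}$ returns to $I_k$.

Let $J\subset I_k$ be an interval exchanged by the induced map, with return time $n$. Write $\Delta'=F_1+F_2$, where $F_2$ is the part supported on $\{\dist\le e^{-k/2}\}$. The iterates of $J$ are disjoint, so
$$
\int_J|F_2^{(n)}|\le\|F_2\|_1=O(ke^{-k/2}).
$$
Since $\int\Delta'=0$, we have $\int F_1=O(ke^{-k/2})$. Also $\operatorname{Var}F_1=O(k)$. By~\eqref{koksma}, $|F_1^{(n)}|\le e^{(1-\kappa)k+o(k)}$. So the oscillation of $\Delta^{(n)}$ on $J$ is at most $e^{-\kappa k+o(k)}$.

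As $\partial\Delta=0$, the sums of $\Delta$ over returns to $I_k$ are therefore within $e^{-\kappa k+o(k)}$ of the values of a class $w_k\in H^1(S,\R)$. Comparing levels $k$ and $k+1$ gives
$$
\|w_{k+1}-w_k\|_k\le e^{-\kappa k+o(k)}.
$$
Split $w_k=w_k^++w_k^-$ along $E^+\oplus E^-$. By (R2), $w_k^+$ converges to some $w\in E^+$, and both $\|w_k^+-w\|_k$ and $\|w_k^-\|_k$ are exponentially small in $k$.

So the sums of $\Delta$ over returns to $I_k$ differ from the values of $w$ by exponentially small amounts. Every orbit segment is a concatenation of such returns, with at most $e^{o(k)}$ of level $k$, and of boundedly many single steps. The lemma follows.
\end{proof}

\subsection{Flows with the same model}
\begin{pr}\label{same}
Suppose that $S'=S$ and $I'=I$. Suppose also that either $|\Sigma|=1$, or $\cT'$ is a smooth time change of $\cT$ and there is at most one boundary loop. Then $f$ and $g$ differ by a continuous coboundary.
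\end{pr}
\begin{proof}
We have $Lc=c$. By (R3), $L=\Id$ and $\mu=1$. Put $\Delta=f-g$.

\paragraph{The logarithmic constants agree.}
In Lemma~\ref{match} both limit orbits lie in the same surface $S_\infty$. Two passages of $x$, and the simultaneous passages of $y$, determine relative classes with the same vertical period. These classes are equal, so they have the same endpoints in $\Sigma$. If $|\Sigma|\ge2$, it follows that simultaneous passages belong to the same point of $\Sigma$. This is trivially true if $|\Sigma|=1$.

They are also on the same side of this point, as $d'=d$. So $f$ and $g$ have the same constant on each side of each discontinuity. In particular $A=A'$, and $\Delta$ satisfies the derivative bounds of Lemma~\ref{reduce}. Proposition~\ref{jumps}(c) gives $\int\Delta'=B-B'=0$.

\paragraph{The boundary vanishes.}
If $|\Sigma|=1$, this follows from $\int\Delta'=0$. In the case of a time change, $\Delta$ is the integral along return arcs of a smooth function $\psi$ on $M$. This function vanishes at the saddles, because the constants agree.

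At an interior saddle $P$, the one-sided limits of $\Delta$ are then sums of integrals of $\psi$ along separatrix arcs. Each arc occurs twice in $\partial_P\Delta$, with opposite signs. So $\partial_P\Delta=0$. At most one point of $\Sigma$ remains, and there $\partial_P\Delta=\int\Delta'=0$.

\paragraph{The class $w$ vanishes.}
Let $w\in E^+$ be given by Lemma~\ref{reduce}. Consider a $(j,b)$-return with $b\le b_0$ and $j$ large. Since $L=\Id$, the cycle $\gamma-\gamma'$ is null-homologous.

For an interval $J\subset I$, the numbers of visits to $J$ by the two orbit segments differ, up to a bounded error, by the intersection number of $\gamma-\gamma'$ with $J$. This number depends only on the endpoints of $J$. Replacing $J$ by a path of length $e^{o(j)}$ in $S_j$, we see that it is at most $e^{bj+o(j)}$.

By~\eqref{tame}, both orbit segments stay at distance at least $e^{-Kj}$ from the discontinuities, for some constant $K$. On that region $g$ has supremum and variation $O(j)$. Integration by parts gives
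$$
|g^{(n)}(x)-g^{(n')}(y)|\le e^{bj+o(j)} .
$$
With~\eqref{sync}, this gives $|\Delta^{(n)}(x)|\le e^{bj+o(j)}$, and hence $|w(\gamma)|\le e^{bj+o(j)}$. These $\gamma$ span $H_1(S,\Q)$, so by Cramer's rule $\|w\|_j\le e^{Kbj+o(j)}$. As $b$ is arbitrary and $w\in E^+$, we get $w=0$.

\paragraph{Conclusion.}
The Birkhoff sums of $\Delta$ are bounded. Double the orbits of the discontinuities to obtain a minimal homeomorphism of a Cantor set. By the Gottschalk--Hedlund theorem, $\Delta=U\circ T-U$ with $U$ continuous on this set.

The jump of $U$ at a doubled point is constant along each separatrix. It also tends to zero along the separatrix, by uniform continuity. So $U$ is continuous on $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{timechange}]
Suppose that the flows are not disjoint. After normalising the areas, $\eta'=m\eta$ for some $m>0$. So we may take $S'=S_{\log m}$, and then $c'=mc$. By (R3), $L=m\,\Id$, and hence $\mu=m^2$. By~\eqref{mu}, $m=1$. Thus $S'=S$, and Proposition~\ref{same} applies.
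\end{proof}

\begin{proof}[Proof of Theorem~\ref{arnold}]
Suppose that the flows are not disjoint. Write $S=\R^2/\Lambda$ and $S'=\R^2/\Lambda'$, with the marked points at the origin. Since $Lc=c'$ and $\eta'\circ L=\mu\eta$, the map $L$ has the form
$$
(x,y)\mapsto(\mu x,\ y+\nu x),\qquad |\mu|=1 .
$$
In the coordinates of $S_j$ and $S_j'$ it converges to $L_\infty(x,y)=(\mu x,y)$.

In Lemma~\ref{match}, the pairs $(d,t)$ of the limit passages are, up to a fixed reflection, the points of a translate of the limit lattice in the strip $0<t<1$. Their differences generate that lattice. So $L_\infty\Lambda_\infty=\Lambda'_\infty$.

Along the sequence of scales, choose convergent bases of the two lattices. The matrices of $L$ in these bases are rational with bounded denominators, and they converge to an element of $GL_2(\Z)$. So they are eventually equal to it, and $L\Lambda=\Lambda'$.

Thus $L$ identifies the two oriented foliations, and preserves $\eta$ up to sign. Reversing the orientation of $M'$ changes the signs of $\eta'$ and $\Omega'$, but not the flow. So we may assume that $S$ is a model for both flows, and Proposition~\ref{same} applies.
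\end{proof}

\section{Proof of Theorem~\ref{exotic}}\label{se:ex}
\subsection{The family}
Take the torus $\T\times[0,1]$ with $(x,1)$ identified with $(x+\alpha,0)$, and the vertical flow with Hamiltonian $x$. Inside a small box, modify the Hamiltonian so as to create one centre and one saddle with a loop. An orbit crossing the box leaves it at the level at which it entered. Its delay is a function $\phi$ of that level, with one logarithmic singularity, which we place at $0$.

Insert this box in the lower half of the torus, and an identical copy, translated horizontally by $\beta$, in the upper half. The resulting flow $\cT_{\alpha,\beta}$ is the special flow over the rotation by $\alpha$ under
$$
f_\beta(x)=1+\phi(x)+\phi(x-\beta).
$$

\subsection{Proof}
We pass to the limit in a sequence of small coboundaries, as in the constructions for step functions in~\cite{GP}. The basic step exchanges the two saddles when they almost lie on one orbit.

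Let $\beta=n\alpha+s$ with $s$ small, and put $\beta^*=n\alpha-s$ and $\psi(x)=\phi(x)-\phi(x-s)$. Then
\begin{equation}\label{swap}
f_\beta(x)-f_{\beta^*}(x-s)=\psi(x)-\psi(x-n\alpha)=U(x+\alpha)-U(x),
\end{equation}
where $U(x)=\sum_{i=1}^n\psi(x-i\alpha)$. The singularity of $\phi$ is logarithmic, so
$$
\|U\|_1\le n\|\psi\|_1=O\big(n|s|\log(1/|s|)\big).
$$

Let $r_n=1/(n\log n\log\log n)$. Then $\sum r_n=\infty$ and $nr_n\log(1/r_n)\to0$. For almost every $\alpha$, almost every $\beta$ lies in infinitely many of the intervals $[n\alpha-r_n,n\alpha+r_n]$; see~\cite[Chapter~VII]{Ca}. Fix such an $\alpha$, for which also $E_\alpha=\{\beta:(\alpha,\beta)\in E\}$ has full measure.

By Vitali's covering theorem, almost all of $\T$ is covered by a disjoint family of these intervals, with all $n$ as large as we wish. Reflecting each of them in its centre defines a measure-preserving involution of $\T$. We can therefore choose inductively involutions $\iota_k$ and numbers $\vep_k>0$ such that:
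\begin{itemize}
\item \eqref{swap} holds for $\beta^*=\iota_k\beta$, with $\|U\|_1\le2^{-k}$ and $|s|\le2^{-k}$;
\item $|\iota_k\beta-\beta|>\vep_k$ outside a set of measure $2^{-k}$;
\item $\sum_{l>k}\sup|\iota_l-\Id|<\vep_k/3$.
\end{itemize}

For $\omega\in\{0,1\}^\N$ put $\beta_0=\beta$ and $\beta_k=\iota_k^{\omega_k}\beta_{k-1}$, and let $\Theta_\omega\beta=\lim\beta_k$. Each $\Theta_\omega$ preserves Lebesgue measure. Summing the translated identities~\eqref{swap} in $L^1$, we find that $f_\beta$ differs from a translate of $f_{\Theta_\omega\beta}$ by a measurable coboundary. So $\cT_{\alpha,\beta}$ and $\cT_{\alpha,\Theta_\omega\beta}$ are isomorphic.

Give $\omega$ the symmetric Bernoulli measure. By Fubini's theorem and the Borel--Cantelli lemma, for almost every $\beta$ and almost every $\omega$ we have $\Theta_\omega\beta\in E_\alpha$, and $|\iota_k\beta_{k-1}-\beta_{k-1}|>\vep_k$ for all large $k$. For such $k$, the two cylinders obtained from $\omega_1,\dots,\omega_{k-1}$ by choosing $\omega_k$ lead to disjoint sets of limits.

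It follows that the distribution of $\Theta_\omega\beta$ has no atom. Indeed, the preimage of an atom would meet both cylinders, for all large $k$, at each of its density points. So we obtain uncountably many $\beta'\in E_\alpha$ with $\cT_{\alpha,\beta'}$ isomorphic to $\cT_{\alpha,\beta}$.

Finally, a topological orbit equivalence multiplies the unique transverse invariant measure by a constant $\lambda$, and carries absolute and relative periods to absolute and relative periods. So $\lambda(\Z+\Z\alpha)=\Z+\Z\alpha$, which leaves countably many $\lambda$. Each $\lambda$ leaves countably many values of the relative period. Hence each orbit equivalence class contains only countably many $\beta'$, and uncountably many classes occur.\qed

\end{document}
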